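\documentclass[11pt]{amsart}
\usepackage{amssymb,hyperref}
\usepackage[a4paper,margin=2.6cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}{Problem}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem*{remarks}{Remarks}

\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\N}{\mathbb N}
\newcommand{\PP}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CA}{\mathcal A}
\newcommand{\CB}{\mathcal B}
\newcommand{\CC}{\mathcal C}
\newcommand{\CF}{\mathcal F}
\newcommand{\CG}{\mathcal G}
\newcommand{\CP}{\mathcal P}
\newcommand{\CQ}{\mathcal Q}
\newcommand{\ve}{\varepsilon}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\e}{\mathrm e}
\newcommand{\one}{\mathbf 1}
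\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\st}{st}
\numberwithin{equation}{section}

\begin{document}

\title[Gowers uniformity along arbitrarily many forms]{Gowers uniformity along arbitrarily many forms and applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that Gowers norms control correlations along any number of forms of degree $d$, as soon as the Birch rank exceeds a constant that depends on $d$ alone. The averages are taken over a suitable finite family of sublattices, and there may be far more forms than variables. The proof combines Birch's theorem with a sampling argument from coding theory. For forms $P_1,\dots,P_r$ of large rank we deduce the following. $(i)$ If they take a common non-zero value at a rational point, then every set of positive upper density contains $kP_1(x),\dots,kP_r(x)$ non-trivially. This gives a criterion for the density regularity of Veronese varieties. $(ii)$ If they are pairwise non-proportional, then the Liouville function takes all $2^r$ sign patterns on their values, and these values are simultaneously smooth for a Zariski dense set of primitive vectors.
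\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $P_1,\dots,P_r\in\Z[x_1,\dots,x_n]$ be forms and let $g_1,\dots,g_r\colon\Z\to\C$ be bounded. This article concerns the averages
\begin{equation}\label{E:main}
\E_x\ g_1(P_1(x))\cdots g_r(P_r(x)).
\end{equation}
For indicator functions they count patterns in sets of integers. For the Liouville function $\lambda$ they are the subject of Chowla's conjecture.

When the forms are linear and pairwise independent, \eqref{E:main} is controlled by Gowers norms, and two variables suffice however large $r$ is. This fact underlies the work of Green, Tao and Ziegler \cite{GT10,GTmob,GTZ}. It also underlies the work of Frantzikinakis and Host \cite{FH}, who proved that aperiodic multiplicative functions are Gowers uniform, and who derived cases of Chowla's conjecture and the first partition regularity results for pairs of variables in homogeneous ternary quadratic equations.

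For general forms of degree $d\geq2$ the available tool is the circle method. It requires the \emph{Birch rank}
$$
\rk(P):=\operatorname{codim}\{x\in\C^n\colon\nabla P(x)=0\}
$$
to be large, and for a system it requires a number of variables that grows with $r$. The growth is quadratic in \cite{Bi} and linear for generic systems in \cite{RM}. Some growth is unavoidable for a method that describes the joint distribution of the values: when $r>n$, the vector $(P_1(x),\dots,P_r(x))$ is confined to a proper subvariety. This suggests two questions.
\begin{enumerate}
\item Do Gowers norms control \eqref{E:main} under a rank condition that is independent of $r$?
\item Under such a condition, is there a Szemer\'edi theorem for the pattern $P_1(x),\dots,P_r(x)$, which has no translation invariance?
\end{enumerate}
We answer the second question positively, and the first one for suitable averages.

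\begin{theorem}[Control by Gowers norms I]\label{T:simple}
For every $d\geq2$ there is $B(d)$ with the following property. Let $P_1,\dots,P_r$ be pairwise non-proportional forms of degree $d$ and rank at least $B(d)$, and let $\ve>0$. There is a finite family of linear maps $M\colon\Z^{d^22^d+1}\to\Z^n$, with all $P_i\circ M$ non-zero, such that
$$
\limsup_{N\to\infty}\ \E_M\Bigl|\E_{u\in[N]^{d^22^d+1}}\prod_{i=1}^rg_i(P_i(Mu))\Bigr|\leq\ve
$$
whenever $|g_i|\leq1$ for all $i$ and at least one $g_i$ is Gowers uniform of every order.
\end{theorem}

Nothing is assumed about linear combinations of the forms, which may satisfy many linear and non-linear relations. There are two limitations. The constant $B(d)$ is very large, so binary forms are not covered. Also, the averages run over sublattices that depend on $\ve$, and we do not obtain an asymptotic formula on the full box $[N]^n$. The second limitation does no harm in existence problems, to which we now turn.

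\subsection*{A density theorem for values of forms}
Suppose that the forms take the same non-zero value at a rational point. Theorem~\ref{T:density} states that every set of positive upper density contains distinct numbers
$$
kP_1(x),\ \dots,\ kP_r(x),\qquad k\in\Q,\ x\in\Z^n.
$$
In the polynomial Szemer\'edi theorem \cite{BL} the pattern contains a free translation variable, and there is none here. Among patterns without one, the circle method handles equations in sufficiently many variables \cite{BP,CLP}, and multiplicative functions handle pairs \cite{FH,FKM}. Theorem~\ref{T:density} gives density regularity, and hence partition regularity in all variables, for non-linear systems whose codimension is arbitrarily large compared with their dimension.

\subsection*{Sign patterns of the Liouville function}
Chowla's conjecture for forms is known for products of linear forms \cite{GT10,GTmob,GTZ}, for such products multiplied by certain definite binary quadratic forms \cite{FH}, and for binary cubic forms \cite{He}. It is also known for a single polynomial of large rank, by work of Destagnol and Sofos \cite{DS} and of Wang and Yang \cite{WY}. See \cite{DLS} for systems within reach of the circle method and \cite{Te} for sign changes in one variable. We prove that all sign patterns of $(\lambda(P_i(x)))_{i\leq r}$ occur, for every $r$. In particular, in a fixed number of variables, $\lambda$ changes sign on products of arbitrarily many irreducible forms of degree $d$ and large rank.

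\subsection*{Smooth values}
Any number of forms of degree $d$ and large rank take simultaneously smooth values. On the sublattices above, this happens with approximately the probability predicted by the Dickman function.

\section{Precise statements of the main results}

\subsection{Control by Gowers norms}
Fix $d\geq2$. Define
\begin{equation}\label{E:dims}
n_0:=d^22^d,\qquad n_\ell:=d^22^d\binom{n_{\ell-1}+d-1}{d-1}^2\quad(1\leq\ell\leq d),\qquad B(d):=n_d.
\end{equation}
The parameter $N$ runs through a sequence of reals tending to infinity, and functions on $\Z$ are allowed to depend on $N$. Gowers norms on intervals are normalized as in \cite[Section~2.1]{FH}.

\begin{definition}
A bounded function $g\colon\Z\to\C$ is \emph{uniform} if $\|g\|_{U^s[-CN^d,CN^d]}\to0$ for all $s,C\in\N$ with $s\geq2$. A \emph{cell} is a set
$$
\CC_N=\{u\in N\CB\colon u\equiv u_0\bmod Q\},
$$
where the box $\CB$, the integer vector $u_0$ and the modulus $Q$ do not depend on $N$.
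\end{definition}

Uniformity is preserved by multiplication with the indicator of an interval \cite[Lemma~A.1]{FH}. By Fourier expansion the same holds for a fixed residue class, so it is also preserved by $g\mapsto g(\kappa\,\cdot)$ for fixed $\kappa\in\N$. The next notion allows us to impose local conditions on the sublattices.

\begin{definition}
A set $\CA$ of integer matrices with $n$ rows is \emph{rich} if it contains the identity and has the following property. For every $A\in\CA$ with $j$ columns and every $2\leq j'\leq j$, the integer $j\times j'$ matrices $A'$ with $AA'\in\CA$ are Zariski dense.
\end{definition}

For example, given a non-zero form $\Theta$, the injective matrices $A$ with $\Theta\circ A\neq0$ make up a rich set $\CA_\Theta$.

\begin{theorem}[Control by Gowers norms II]\label{T:control}
Let $P_1,\dots,P_r\in\Z[x_1,\dots,x_n]$ be distinct non-constant forms of degree at most $d$, where $n\geq B(d)$. Call $j$ \emph{eligible} if $P_j$ has degree $d$ and rank at least $B(d)$ and is proportional to no other $P_i$. Let $\ve>0$ and let $\CA$ be rich. There are $A\in\CA$ with $n_0$ columns and a finite non-empty multiset $Y\subset\Z^n$ such that
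$$
\limsup_{N\to\infty}\ \E_{y\in Y}\Bigl|\E_{(z,t)\in\CC_N}\prod_{i=1}^rg_i\bigl(P_i(Az+ty)\bigr)\Bigr|\leq\ve
$$
for every cell $\CC_N\subset\Z^{n_0}\times\Z$ and all $g_1,\dots,g_r$ of modulus at most $1$, provided that $g_j$ is uniform for some eligible $j$.
\end{theorem}

We write $M_y$ for the map $u=(z,t)\mapsto Az+ty$. Theorem~\ref{T:simple} is the case $\CA=\CA_{P_1\cdots P_r}$.

Here is the idea of the proof. Let $y$ range over $[H]^n$ and restrict the polynomials $P_i(y+\cdot\,)$ to a subspace of small dimension. For each $i$ there are only $O(H^D)$ restrictions, with $D$ much smaller than $n$. Suppose that the values of $g_j$ at the different restrictions of $P_j$ behave like independent signs. Then a counting argument shows that they cannot correlate with the other factors, however many there are. The required independence is a correlation estimate of the same kind as the one we started with, but for polynomials with a common leading form. After $d$ such steps the polynomials differ by constants, and we are left with a polynomial progression.

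\subsection{Density regularity}

\begin{theorem}[Density theorem]\label{T:density}
Let $P_1,\dots,P_r\in\Q[x_1,\dots,x_n]$ be distinct forms of degree $d$ and rank at least $B(d)$. Suppose that $P_1(e)=\dots=P_r(e)\neq0$ for some $e\in\Q^n$. Let $E\subset\N$ have positive upper density. Then there are $k\in\Q$ and $x\in\Z^n$ such that $kP_1(x),\dots,kP_r(x)$ are distinct elements of $E$. Moreover, $x$ can be chosen outside any given projective hypersurface.
\end{theorem}

The forms $P(z)+iw^d$, $1\leq i\leq r$, give Szemer\'edi's theorem. For linear systems with solutions in distinct integers, density regularity is equivalent to $(1,\dots,1)$ being a solution \cite{FGR}. Frantzikinakis and Host asked whether the absence of local obstructions suffices for conics \cite[Problem~5]{FH}. We do not treat conics, but we settle the corresponding question for Veronese varieties of large dimension.

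\begin{corollary}\label{C:veronese}
Let $P_1,\dots,P_r$ be distinct rational forms of degree $d$ and rank at least $B(d)$ that define an embedding $\PP^{n-1}\to\PP^{r-1}$, with image $V$. The following are equivalent.
\begin{enumerate}
\item Every set of positive upper density contains distinct $m_1,\dots,m_r$ with $(m_1:\dots:m_r)\in V$.
\item Every infinite arithmetic progression in $\N$ contains such numbers.
\item $(1:\dots:1)\in V$.
\end{enumerate}
\end{corollary}

\begin{proof}
Clearly (1) implies (2). Applying (2) to $1+q\N$ shows that every integer form vanishing on $V$ vanishes at $(1,\dots,1)$ modulo every $q$, which gives (3). Under (3), the preimage of $(1:\dots:1)$ is a single point, so it is rational. Theorem~\ref{T:density} then gives (1).
\end{proof}

\subsection{Multiplicative functions}
We extend multiplicative functions to even functions on $\Z$ that vanish at $0$. A multiplicative function of modulus at most $1$ is \emph{aperiodic} if it has mean zero on every infinite progression. By \cite[Theorem~2.5]{FH} such functions are uniform, so any of them may serve as $g_j$ in Theorem~\ref{T:control}. We record three consequences, in which $\rho$ is the Dickman function.

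\begin{theorem}\label{T:signs}
Let $P_1,\dots,P_r$ be pairwise non-proportional integer forms of degree $d$ and rank at least $B(d)$.
\begin{enumerate}
\item For every $\omega\in\{\pm1\}^r$, the primitive vectors $x$ with $\lambda(P_i(x))=\omega_i$ for all $i$ are Zariski dense in $\PP^{n-1}$.
\item Let $\ve>0$ and $v\geq1$. There are $A$, which may be chosen in any $\CA_\Theta$, and $Y$ such that the following holds for all large $N$ and all but a proportion $\ve$ of the $y\in Y$. As $u$ ranges over $[N]^{n_0+1}$, each sign pattern of $(\lambda(P_i(M_yu)))_i$ has frequency within $\ve$ of $2^{-r}$. The frequency with which no $P_i(M_yu)$ has a prime factor above $N^{d/v}$ is within $\ve$ of $\rho(v)^r$.
\end{enumerate}
\end{theorem}

\begin{theorem}[Sign changes]\label{T:chowla}
Let $P$ be a non-zero integer form whose irreducible factors of odd multiplicity have degree at most $d$. Suppose that one of these factors has degree $d$ and rank at least $B(d)$. Then $\lambda(P(x))$ takes each of the values $\pm1$ on a Zariski dense set of primitive vectors.
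\end{theorem}

\begin{problem}
For $d\geq3$, does Theorem~\ref{T:simple} hold with the average taken over $[N]^n$?
\end{problem}

\begin{problem}
In the absence of local obstructions, do forms as in Theorem~\ref{T:signs} take simultaneously prime values?
\end{problem}

\subsection{Structure of the article}
Section~\ref{S:base} treats polynomials that differ by constants. Sections~\ref{S:translates} and~\ref{S:sampling} supply the arithmetic and the probabilistic parts of the inductive step. Theorem~\ref{T:control} is proved in Section~\ref{S:control}, and the applications are proved in Sections~\ref{S:mult} and~\ref{S:density}.

\subsection{Notation and conventions}
We write $[N]$ for the set of positive integers up to $N$, $\E$ for averages and expectations, and $\e(x)$ for $e^{2\pi ix}$. A polynomial $F$ has leading form $F^\top$ and homogenization $F^*(x,t):=t^{\deg F}F(x/t)$. The rank of a form is at least the rank of its restriction to any subspace, since intersecting a cone with a subspace does not increase its codimension. A reducible form has rank at most $2$.

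\section{Polynomials that differ by constants}\label{S:base}

We quote two results. The first is due to Birch \cite{Bi} for forms of equal degree. The general case is \cite[Theorem~1.2, Corollary~1.3, Theorem~1.6]{BHB}. For inhomogeneous polynomials see the comment after Theorem~1.2 there, and \cite{FM}.

\begin{theorem}\label{T:Birch}
Let $F_1,\dots,F_R$ be non-constant integer polynomials of degree at most $d$, and let $D$ be the sum of their degrees. Suppose that, for each degree that occurs, the gradients of the leading forms of that degree are linearly independent outside a set of codimension greater than $R^2d^22^{d-1}$. Then the proportion of common zeros in a cell $\CC_N$ is $(\mathfrak S\mathfrak J+o(1))N^{-D}$, where
$$
\mathfrak J=\int_{\R^R}\E_{x\in\CB}\,\e\Bigl(\sum_i\gamma_iF_i^\top(x)\Bigr)d\gamma,\qquad
\mathfrak S=\prod_p\lim_{j\to\infty}p^{jR}\,\PP\bigl(p^j\mid F_i(x)\text{ for all }i\bigr).
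$$
In the factor at $p$, the point $x$ is uniform in the $p$-adic closure of the class $u_0\bmod Q$. The integral, the product and the associated singular series converge absolutely.
\end{theorem}

The second is a special case of a theorem of Kravitz, Kuca and Leng \cite[Theorem~1.1]{KKL}. They obtain a box norm along progressions of bounded step and length comparable to $X$, and by Cauchy--Schwarz this is controlled by a Gowers norm.

\begin{theorem}\label{T:KKL}
Let $c_1,\dots,c_k$ be distinct integers, $k\geq2$. There is $s$ such that, if $|g|\leq1$, $g$ is supported in $[-X,X]$ and $\|g\|_{U^s[-X,X]}\to0$ as $X\to\infty$, then
$$
\E_{|t|\leq X^{1/d}}\sum_m\prod_{j=1}^kg(m+c_jt^d)=o(X).
$$
\end{theorem}

\begin{proposition}\label{P:base}
Let $F\in\Z[z_1,\dots,z_n]$ have degree $d$ and $\rk(F^\top)\geq n_0$. Let $c_1,\dots,c_k$ be distinct integers, $k\geq1$, and let $g\colon\Z\to[-1,1]$ be uniform. Then, for every cell,
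$$
\E_{(z,t)\in\CC_N}\prod_{j=1}^kg\bigl(F^*(z,t)+c_jt^d\bigr)\to0.
$$
\end{proposition}

\begin{proof}
We may suppose that $g$ vanishes outside $[-X,X]$, where $X=CN^d$ and $C$ is a large constant. Put $\Phi_t(m):=\prod_jg(m+c_jt^d)$ and $\wh\Phi_t(\alpha):=\sum_m\Phi_t(m)\e(-\alpha m)$. We claim that
\begin{equation}\label{E:hatPhi}
\sup_\alpha\ \E_{|t|\leq X^{1/d}}|\wh\Phi_t(\alpha)|^2=o(X^2).
\end{equation}
For $k=1$ this follows from $U^2$-uniformity. For $k\geq2$, put $g_h(m):=g(m)g(m+h)$. The left side is at most $\sum_{|h|\leq2X}|\E_t\sum_m\prod_jg_h(m+c_jt^d)|$. Since $g$ is $U^{s+1}$-uniform, $g_h$ has $U^s$-norm $o(1)$ for all but $o(X)$ values of $h$. Theorem~\ref{T:KKL} now gives \eqref{E:hatPhi}.

The cell is a product, and from now on $z,z'$ and $t$ range over its factors. Let $S_t(\alpha):=\sum_z\e(\alpha F^*(z,t))$. We must show that $\sum_t\int_0^1S_t\wh\Phi_t=o(N^{n+1})$.

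Let $\mathfrak M$ be the set of $\alpha$ within $LN^{-d}$ of a fraction with denominator at most $L$. The integral $\int_0^1\sum_t|S_t|^2$ counts the zeros of the form $F^*(z,t)-F^*(z',t)$. This form has rank at least $n_0$, so Theorem~\ref{T:Birch} evaluates the integral. For fixed $L$, Riemann sums show that the part over $\mathfrak M$ is given by the same formula with $\mathfrak S$ and $\mathfrak J$ truncated at $L$. Subtracting, as in \cite{WY}, we get
$$
\int_{[0,1]\setminus\mathfrak M}\sum_t|S_t|^2\leq(\ve_L+o(1))N^{2n+1-d},\qquad\text{where }\ve_L\to0\text{ as }L\to\infty.
$$
By Parseval, $\sum_t\int|\wh\Phi_t|^2\ll N^{d+1}$. Hence the complement of $\mathfrak M$ contributes $O\bigl((\ve_L^{1/2}+o(1))N^{n+1}\bigr)$. The set $\mathfrak M$ has measure $O_L(N^{-d})$, so by \eqref{E:hatPhi} and the trivial bound for $S_t$ it contributes $o(N^{n+1})$. Let $L\to\infty$.
\end{proof}

\section{Restrictions of a polynomial to parallel subspaces}\label{S:translates}

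In this section $n'\geq2$, $R:=\binom{n'+d-1}{d-1}$, and $P$ is an integer form of degree $d$ in $n$ variables with $\rk(P)\geq R^2d^22^d$. For an $n\times n'$ matrix $A$, let $P_\alpha(y)$ be the coefficient of $z^\alpha$ in $P(y+Az)$. We consider the $R$ multi-indices with $|\alpha|<d$ and put $D:=\sum_{|\alpha|<d}(d-|\alpha|)$. Gradients are taken in $y$. The first lemma is proved by Birch's device of intersecting with a diagonal.

\begin{lemma}\label{L:generic}
Let $G$ be a non-constant form of degree at most $d$ that is not proportional to $P$. The following hold for all $A$ outside a proper subvariety.
\begin{enumerate}
\item $P\circ A$ has rank $n'$.
\item For each $j<d$, the vectors $\nabla P_\alpha(y)$, $|\alpha|=j$, are independent outside a set of codimension greater than $R^2d^22^{d-1}$.
\item The $R+1$ vectors $\nabla G(y)$ and $\nabla P_\alpha(y)$, $|\alpha|<d$, are independent for generic $y$.
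\end{enumerate}
\end{lemma}

\begin{proof}
Since $n'\leq\rk(P)$, part (1) is Bertini's theorem.

Let $W(y):=y_1^{d-\deg G}\nabla G(y)$. Fix complex numbers $\delta_*$ and $\delta_\alpha$, with $\delta_\alpha\neq0$ for some $\alpha\neq0$, and consider
$$
Z:=\Bigl\{(y,A)\colon\delta_*W(y)+\sum_\alpha\delta_\alpha\nabla P_\alpha(y)=0\Bigr\}.
$$
Every term is homogeneous of degree $d-1$ in $(y,A)$, so $Z$ is a cone. For $c\in\C^{n'}$, intersect $Z$ with the $n$-dimensional subspace on which the $i$-th column of $A$ is $c_iy$ for all $i$. By Euler's identity, the equation becomes
$$
\delta_*W(y)+\chi(c)\nabla P(y)=0,\qquad\chi(c):=\sum_\alpha\delta_\alpha\frac{(d-1)!}{(d-1-|\alpha|)!}\,\frac{c^\alpha}{\alpha!}.
$$
The polynomial $\chi$ is non-constant, so $|\chi(c)|$ can be made arbitrarily large. By upper semicontinuity of dimension in projective families, the intersection then has dimension at most $n-\rk(P)$. Hence $Z$ has codimension at least $\rk(P)$.

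The union of these cones over the $R+1$ parameters is constructible, of codimension at least $\rk(P)-R-1>R^2d^22^{d-1}$. The same bound holds for its fibre over a generic $A$. This proves (2) for $j\geq1$, and the case $j=0$ is the hypothesis on $P$.

For (3) it remains to check that $\nabla G$ and $\nabla P$ are generically independent. Otherwise the forms $G,P$ are algebraically dependent, so $G^a=cP^b$ for some $a,b\geq1$. As $P$ is irreducible and $\deg G\leq d$, this makes $G$ proportional to $P$.
\end{proof}

For a polynomial $F$ and a given $A$, we write $F_y$ for the polynomial $z\mapsto F(y+Az)$.

\begin{lemma}\label{L:collisions}
Let $F,G$ be integer polynomials with $F^\top=P$. Let $A$ be an integer matrix that satisfies the conclusions of Lemma~\ref{L:generic} for $G^\top$. As $H\to\infty$, the number of pairs $y,y'\in[H]^n$ with $F_y=F_{y'}$ is $O(H^{2n-D})$. The number of those that also satisfy $G(y)=G(y')$ is $o(H^{2n-D})$.
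\end{lemma}

\begin{proof}
The condition $F_y=F_{y'}$ is a system of $R$ equations with leading forms $P_\alpha(y)-P_\alpha(y')$. By part (2), Theorem~\ref{T:Birch} applies to it, and this gives the first bound.

Let $\Phi:=(P_\alpha)_{|\alpha|<d}\colon[0,1]^n\to\R^R$. By part (3), the image of Lebesgue measure under $(\Phi,G^\top)$ is absolutely continuous. Let $f$ be the density of the image under $\Phi$, and let $\mu_c$ be the conditional measure on $\Phi^{-1}(c)$. For almost every $c$, the distribution of $G^\top$ under $\mu_c$ has no atoms.

Let $\nu_H$ give mass $H^{D-2n}$ to $(y/H,y'/H)$ for every solution of $F_y=F_{y'}$. The convergence of the singular integral shows that $f\in L^2$. By Theorem~\ref{T:Birch} and Plancherel's theorem, $\nu_H(\CB)\to\nu(\CB)$ for every box $\CB\subset[0,1]^{2n}$, where
$$
\nu:=\mathfrak S\int f(c)^2\,\mu_c\otimes\mu_c\,dc.
$$
This finite measure vanishes on the compact set $\{G^\top(y)=G^\top(y')\}$. So a neighborhood of that set is covered by a finite union of boxes of arbitrarily small measure. For large $H$, this neighborhood contains $(y/H,y'/H)$ whenever $G(y)=G(y')$.
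\end{proof}

\section{A sampling lemma}\label{S:sampling}

The next lemma says that independent signs on the parts of one partition cannot correlate with a product of signs on the parts of partitions transverse to it. The random sampling in the proof is the argument by which Katz and Trevisan \cite{KT} bound the rate of locally decodable codes. The union bound is the one familiar from the deduction of Sarnak's conjecture from Chowla's.

\begin{lemma}\label{L:sampling}
Let $\CP_0,\dots,\CP_k$ be partitions of a finite set $\Omega$, each with at most $K$ parts, and all refining a partition $\CQ$. Suppose that at most $C|\Omega|^2/K$ ordered pairs lie in a common part of $\CP_0$. Suppose also that at most $\eta|\Omega|^2/K$ of these pairs lie in a common part of $\CP_i$ for some $i\geq1$.

Let $\xi_i\colon\Omega\to\{\pm1\}$ be random functions, constant on the parts of $\CP_i$, with any joint distribution. Put
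$$
\tau:=\sum_J\Bigl|\E\prod_{c\in J}\xi_0(c)\Bigr|,
$$
where $J$ runs over the non-empty sets of parts of $\CP_0$ that lie in a single part of $\CQ$. Then, for $0<\theta<1$,
$$
\frac1{|\Omega|}\sum_{y\in\Omega}\Bigl|\E\prod_{i=0}^k\xi_i(y)\Bigr|\leq(\theta^{-k}\eta)^{1/2}+(2\theta kC)^{1/2}+\tau.
$$
\end{lemma}

\begin{proof}
For suitable deterministic signs $w(y)$, the sum over $y$ equals $\E\sum_{c\in\CP_0}\xi_0(c)a(c)$, where
$$
a(c):=\sum_{y\in c}w(y)\prod_{i\geq1}\xi_i(y).
$$
Mark each part of each of $\CP_1,\dots,\CP_k$ with probability $\theta$, independently of one another and of the $\xi_i$. To define $\wt a(c)$, keep in $a(c)$ only those $y$ whose $k$ parts are all marked, multiply by $\theta^{-k}$, and truncate to $[-|c|,|c|]$.

Condition on the $\xi_i$. Before truncation, $\wt a(c)$ has mean $a(c)$. Its variance is at most $\theta^{-k}p(c)$, where $p(c)$ counts the pairs in $c$ that share a part of some $\CP_i$ with $i\geq1$. Truncation can only bring it closer to $a(c)$. By Cauchy--Schwarz,
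$$
\E\sum_c|a(c)-\wt a(c)|\leq\Bigl(\theta^{-k}K\sum_cp(c)\Bigr)^{1/2}\leq(\theta^{-k}\eta)^{1/2}|\Omega|.
$$

Now condition on the marks instead. Let $q\in\CQ$ contain $b_q$ marked parts. The vector $(\wt a(c))_{c\subset q}$ then lies in a fixed set of at most $2^{b_q}$ vectors. If the $\xi_0(c)$, $c\subset q$, were independent uniform signs, the maximum of $\sum_{c\subset q}\xi_0(c)\wt a(c)$ over that set would have expectation at most $(2b_q\sum_{c\subset q}|c|^2)^{1/2}$, by the sub-Gaussian maximal inequality. By Fourier expansion, the density of their actual law with respect to the uniform one is within $\tau$ of $1$. This changes the expectation by at most $\tau|q|$.

Finally, sum over $q$, average over the marks and apply Cauchy--Schwarz, using $\E\sum_qb_q\leq\theta kK$ and $\sum_c|c|^2\leq C|\Omega|^2/K$.
\end{proof}

\section{Proof of the control theorem}\label{S:control}

\subsection{The inductive statement}

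\begin{definition}
Let $0\leq\ell\leq d$. A \emph{system of level $\ell$} is a finite set $\CF$ of non-constant integer polynomials in $n$ variables, with a distinguished element $F$ of degree $d$ such that $\rk(F^\top)\geq n_\ell$, subject to the following.
\begin{itemize}
\item If $\ell<d$, then $n=n_\ell$ and $\deg(F'-F)\leq\ell$ for all $F'\in\CF$.
\item If $\ell=d$, then the elements of $\CF$ are forms of degree at most $d$, and no element other than $F$ is proportional to $F$.
\end{itemize}
An \emph{assignment} is a family of functions $g_{F'}\colon\Z\to\{\pm1\}$, $F'\in\CF$, such that $g_F$ is uniform and $g_{F'}=g_F$ whenever $F'-F$ is constant.
\end{definition}

\begin{proposition}\label{P:induction}
Let finitely many systems of level $\ell$ in $n$ variables be given. Let $\CA$ be rich and $\ve>0$. There are $A\in\CA$ with $n_0$ columns and a finite non-empty multiset $Y\subset\Z^n$ such that
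\begin{equation}\label{E:induction}
\limsup_{N\to\infty}\ \E_{y\in Y}\Bigl|\E_{(z,t)\in\CC_N}\prod_{F'\in\CF}g_{F'}\bigl(F'^*(Az+ty,t)\bigr)\Bigr|\leq\ve
\end{equation}
for each of the systems $\CF$, every assignment and every cell.
\end{proposition}

\begin{proof}
For $\ell=0$, take $A$ to be the identity and $Y=\{0\}$, and apply Proposition~\ref{P:base}. Now let $\ell\geq1$ and assume the result for $\ell-1$. We describe the construction for one system. Every choice below can be made for finitely many systems at once.

\smallskip\noindent\emph{The subspace.}
Let $\CF_0$ consist of the $F'\in\CF$ for which $F'-F$ is constant, and let $F^{(1)},\dots,F^{(k)}$ be the other elements. Put $G_i:=F^{(i)}-F$ if $\ell<d$, and $G_i:=F^{(i)}$ if $\ell=d$. In both cases $G_i^\top$ is non-constant and not proportional to $F^\top$.

Since $\CA$ is rich, there is $A_1\in\CA$ with $n'=n_{\ell-1}$ columns that satisfies the conclusions of Lemma~\ref{L:generic} for $P=F^\top$ and for every $G_i^\top$. (If $k=0$, use any linear form in place of $G_i^\top$.) The rank hypothesis of that lemma holds by \eqref{E:dims}. We write $F'_y$ for $z\mapsto F'(y+A_1z)$.

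\smallskip\noindent\emph{The partitions.}
Let $\Omega:=[H]^n$. Let $\CP_0$ be the partition of $\Omega$ according to $F_y$, and let $\CP_i$ be the partition according to $F^{(i)}_y$. Let $\CQ$ be the partition according to the terms of $F_y$ of degree at least $\ell$.

If $\ell=d$, then $\CQ$ is trivial. If $\ell<d$, the terms of degree at least $\ell$ in $F^{(i)}_y-F_y$ do not depend on $y$. In both cases every $\CP_i$ refines $\CQ$.

For $|\alpha|<d$, the coefficient of $z^\alpha$ in any $F'_y$ is an integer of size $O(H^{d-|\alpha|})$. So each partition has at most $K$ parts, where $K$ is a constant multiple of $H^D$. If $y,y'$ share a part of $\CP_0$ and a part of $\CP_i$, then $G_i(y)=G_i(y')$, as one sees by putting $z=0$. By Lemma~\ref{L:collisions}, the hypotheses of Lemma~\ref{L:sampling} hold with $C$ independent of $H$, and with $\eta\to0$ as $H\to\infty$. Fix $\theta$, and then $H$, so that
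$$
(\theta^{-k}\eta)^{1/2}+(2\theta kC)^{1/2}\leq\ve/2.
$$

\smallskip\noindent\emph{The new systems.}
Let $J$ be a non-empty set of parts of $\CP_0$ inside one part of $\CQ$. List the polynomials $F'_y$, where $F'\in\CF_0$ and $y$ runs over representatives of the parts in $J$. Let $\CG_J$ be the set of those that occur an odd number of times.

This set is not empty. Indeed, among the distinct polynomials $F_y$ on the list with a given non-constant part, take the one with the largest constant term. For that $y$, take the $F'\in\CF_0$ with the largest constant term. The resulting $F'_y$ occurs exactly once.

The elements of $\CG_J$ have the leading form $F^\top\circ A_1$, of rank $n_{\ell-1}$, and they agree in degrees at least $\ell$. Hence $\CG_J$, with any element distinguished, is a system of level $\ell-1$. Apply the induction hypothesis to all the $\CG_J$ and to the rich set $\{A'\colon A_1A'\in\CA\}$, with $\ve/2$ divided by the number of sets $J$ in place of $\ve$. This gives $A'$ and $Y'$. Define
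$$
A:=A_1A',\qquad Y:=\{y+A_1y'\colon y\in\Omega,\ y'\in Y'\},
$$
with multiplicities.

\smallskip\noindent\emph{The estimate.}
Fix an assignment, a cell, $N$ and $y'\in Y'$. Let $(z,t)$ be uniform in $\CC_N$ and put $x:=A'z+ty'$. The number $F'^*(A_1x+ty,t)$ depends on $y$ only through $F'_y$, and for $F'\in\CF_0$ it equals $(F'_y)^*(x,t)$. We can therefore apply Lemma~\ref{L:sampling} to
$$
\xi_0(y):=\prod_{F'\in\CF_0}g_F\bigl((F'_y)^*(x,t)\bigr),\qquad
\xi_i(y):=g_{F^{(i)}}\bigl(F^{(i)*}(A_1x+ty,t)\bigr).
$$
It bounds the average over $y\in\Omega$ in \eqref{E:induction} by $\ve/2+\tau(y')$. Since $g_F^2=1$,
$$
\tau(y')=\sum_J\Bigl|\E_{(z,t)\in\CC_N}\prod_{G\in\CG_J}g_F\bigl(G^*(A'z+ty',t)\bigr)\Bigr|.
$$
By the choice of $A'$ and $Y'$ we have $\limsup_N\E_{y'\in Y'}\tau(y')\leq\ve/2$. This proves \eqref{E:induction}.
\end{proof}

\subsection{Proof of Theorem~\ref{T:control}}
Each eligible $j$ makes $\{P_1,\dots,P_r\}$ a system of level $d$. Proposition~\ref{P:induction} gives $A$ and $Y$ for which the conclusion holds for $\pm1$-valued functions, with $2^{-r}\ve$ in place of $\ve$. After splitting into real and imaginary parts, it suffices to extend this bound to functions with values in $[-1,1]$.

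Pass to a sequence of $N$ that realizes the upper limit and satisfies $\sum N^{-d}<\infty$. Let the $\wt g_i(m)$ be independent random signs with means $g_i(m)$. In the expansion of $\|\wt g_j-g_j\|_{U^s[-CN^d,CN^d]}^{2^s}$, only cubes with a repeated vertex have non-zero expectation. The expectation is thus $O_{s,C}(N^{-d})$, and $\wt g_j$ is almost surely uniform. Moreover $\prod_ig_i(P_i(x))=\E\prod_i\wt g_i(P_i(x))$ for every $x$. The bound follows from the triangle inequality and Fatou's lemma.\qed

\section{Applications to multiplicative functions}\label{S:mult}

\subsection{Proof of Theorem~\ref{T:signs}}
Apply Theorem~\ref{T:control} with a sufficiently small $\ve'$ and with $\CA_\Theta$, where we may assume that $\Theta$ is divisible by $\prod_iP_i$. For each $y$, the zeros of $\Theta\circ M_y$ have density zero.

Outside these zeros, the indicator of a sign pattern is $2^{-r}\prod_i(1+\omega_i\lambda(P_i))$. The function $\lambda$ is uniform. By Lachand \cite{La}, so is the indicator of the integers with no prime factor above $N^{d/v}$, minus $\rho(v)$. Part (2) follows by expanding the products and using Markov's inequality.

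For part (1), write $x=M_yu$ and $\bar x:=x/\gcd(x)$. Then $\lambda(P_i(\bar x))=\lambda(\gcd x)^d\lambda(P_i(x))$. The matrix $M_y$ has rank at least $2$. Its Smith normal form shows that, for a sufficiently divisible $Q$, we have $\gcd(x)=\gcd(x,Q)$ outside a set of $u$ of upper density at most $\ve'$. The latter quantity depends only on $y$ and on $u\bmod Q$. Theorem~\ref{T:control} holds on each class modulo $Q$, so for every non-empty $I\subset[r]$,
$$
\limsup_{N\to\infty}\ \E_{y\in Y}\Bigl|\E_{u\in[N]^{n_0+1}}\prod_{i\in I}\lambda(P_i(\bar x))\Bigr|\leq3\ve'.
$$
If $3\ve'<2^{-r}$, every pattern occurs at some $\bar x$ with $\Theta(\bar x)\neq0$. As $\Theta$ may be any non-zero multiple of $\prod_iP_i$, Zariski density follows.\qed

\subsection{Proof of Theorem~\ref{T:chowla}}
Let $P_1,\dots,P_r$ be the irreducible factors of odd multiplicity. One of them is eligible, and $\lambda(P)$ equals $\prod_i\lambda(P_i)$ up to a fixed sign wherever $P\neq0$. Repeat the last argument with $I=[r]$ and with $\Theta$ divisible by $P$.\qed

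\section{Proof of the density theorem}\label{S:density}

We follow the plan of Green and Tao's proof of Szemer\'edi's theorem by regularity \cite{GTreg}. The uniform part of $\one_E$ is removed by Theorem~\ref{T:control}, and the structured part is bounded below by working near the diagonal. Two additions are needed. The lower bound has to be fixed before the sublattices are chosen, so we approximate the structured part twice. Also, $x$ has to stay close to $e$, both projectively and modulo a large integer, so the values $P_i(x)$ are badly distributed. An average over the dilation corrects this.

\subsection{Setting}\label{SS:setting}
After a rational change of variables and a scaling, we may assume that $e$ is the first basis vector, that the $P_i$ have integer coefficients, and that $P_i(e)=1$. The forms are then pairwise non-proportional.

We work in an ultrapower of $\R$. Averages over hyperfinite sets are replaced by their standard parts. Fix a standard $\delta>0$ and an unbounded integer $X$ with $|{}^*E\cap[X]|\geq\delta X$, and put $T:=X^{1/d}$.

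Cells now have an unbounded $N$ and standard $\CB,u_0,Q$. An internal function is uniform if the norms in the definition are infinitesimal. Theorem~\ref{T:control} holds in this setting: uniformity is a countable family of conditions, so a counterexample would give one along a subsequence.

Nilmanifolds $G/\Gamma$ are standard, with $G$ connected and simply connected, and we fix a rational basis of the Lie algebra. A \emph{nilsequence} is a function $m\mapsto F(a^m\Gamma)$, where $F$ is standard, real and continuous and $a\in{}^*G$. A \emph{subnilmanifold} $V$ is a closed orbit of a closed connected subgroup, and $m_V$ is its invariant probability measure.

\subsection{Local distribution of nilsequences}
In this subsection polynomials have standard degree, hyperreal coefficients and no constant term. Fix an unbounded scale $S$. The coefficient $c$ of a monomial of degree $j$ is called \emph{small} if $c=O(S^{-j})$. It is called \emph{rational} if $qc\in{}^*\Z$ for some standard $q\geq1$, and \emph{major} if it is the sum of a small and a rational one. For each $j$ the major coefficients form a $\Q$-vector space.

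A \emph{character} of a rational Lie algebra $\mathfrak h$ is a non-zero rational Lie homomorphism $\mathfrak h\to\R$. A polynomial $p$ with values in $\mathfrak h$ is \emph{irrational} if $\chi\circ p$ has a non-major coefficient for every character $\chi$. We use two facts from \cite{GTnil}.

\begin{enumerate}
\item[(A)] (Theorem~8.6 there, with the erratum.) Let $H=\exp\mathfrak h$ be a rational subgroup and let $o\in G/\Gamma$ be a rational point. Given $\beta>0$ and bounds for the degree and the number of variables, there is a finite set of characters with the following property. If $\chi\circ p$ has a non-major coefficient for each $\chi$ in this set, then the points $\exp(p(u))\,o$, $u\in\CC_N$, are $\beta$-equidistributed in $Ho$ for every cell with $N\asymp S$. In particular, they are equidistributed when $p$ is irrational.
\item[(B)] (Lemma~A.12 there.) If $p$ has rational coefficients, then $\exp(p(u))\Gamma$ is periodic in the integer vector $u$, with a standard period, and its values are rational points.
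\end{enumerate}
In (A) we have used that having only major coefficients is unaffected by the affine substitution that parametrizes a cell. The next lemma is a variant of the factorization theorem of \cite{GTnil}.

\begin{lemma}\label{L:factor}
Let $p$ be a polynomial with values in the Lie algebra of $G$, all of whose monomials have degree divisible by $b$. Then $\exp p=\epsilon h\gamma$, where $\log\epsilon$ has small coefficients, $\log\gamma$ has rational coefficients, and $\log h$ is irrational in a rational subalgebra $\mathfrak h$. The monomials of all three logarithms have degree divisible by $b$.
\end{lemma}

\begin{proof}
By the Baker--Campbell--Hausdorff formula, the conditions on degrees, smallness and rationality are each preserved by products. Among the factorizations that satisfy everything except irrationality, take one with $\dim\mathfrak h$ minimal. Suppose that $\chi\circ\log h=s_1+s_2$ for a character $\chi$, with $s_1$ small and $s_2$ rational. Choose a rational $\xi\in\mathfrak h$ with $\chi(\xi)=1$. The logarithm of $\exp(-s_1\xi)\,h\exp(-s_2\xi)$ takes values in $\ker\chi$, which contradicts minimality.
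\end{proof}

Let $a\in{}^*G$. Apply the lemma in $G$ at scale $X$ with $b=1$, and in $G^r$ at scale $T$ with $b=d$. This gives
$$
a^m=\epsilon_0(m)h_0(m)\gamma_0(m),\qquad(a^{P_i(x)})_{i\leq r}=\epsilon(x)h(x)\gamma(x),
$$
with associated groups $H_0$ and $H$. For $\kappa\in\N$, replacing $x$ by $\kappa^{1/d}x$ gives a factorization of $(a^{\kappa P_i(x)})_i$, whose factors are polynomial in $(\kappa,x)$. By (B), there is a common period $q$ of $\gamma_0(m)\Gamma$ and of $(\kappa,x)\mapsto\gamma(\kappa^{1/d}x)\Gamma^r$. For standard $\sigma\in(0,1)$ and $\kappa\in\N$, define the subnilmanifolds
$$
Z_{\sigma,\kappa}:=\st\bigl(\epsilon_0(\sigma X)\bigr)H_0\gamma_0(\kappa)\Gamma,\qquad
V_{\sigma,\kappa}:=\epsilon_\sigma H\gamma(\kappa^{1/d}e)\Gamma^r,
$$
where $\epsilon_\sigma:=\st\epsilon(\sigma^{1/d}Te)$. They depend on $\kappa$ only modulo $q$, and $\epsilon_\sigma$ stays in a compact set.

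\begin{lemma}\label{L:local}
\begin{enumerate}
\item For continuous $F$ we have $\E_{m\in[X]}F(a^m\Gamma)=\int_0^1\E_{\kappa\bmod q}\int F\,dm_{Z_{\sigma,\kappa}}\,d\sigma$.
\item Given a continuous $\Psi$ on $(G/\Gamma)^r$ and $\beta>0$, there are $\eta>0$ and a non-zero rational form $\Theta$ with the following property, for all $\sigma$ and $\kappa$. Let $M$ be an integer matrix with at most $n$ columns and $\Theta\circ M\neq0$. Let $\CC_N$ be a cell with $N\asymp T$ on which
$$
Mu\equiv e\bmod q,\qquad|\kappa^{1/d}Mu/T-\sigma^{1/d}e|\leq\eta.
$$
Then $\E_{u\in\CC_N}\Psi\bigl((a^{\kappa P_i(Mu)}\Gamma)_i\bigr)$ is within $\beta$ of $\int\Psi\,dm_{V_{\sigma,\kappa}}$.
\item $V_{\sigma,\kappa}$ is contained in $Z_{\sigma,\kappa}^r$ and contains its diagonal.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), split $[X]$ into short intervals and classes modulo $q$, and apply (A).

In (2), the factor $\gamma$ is constant on the cell modulo $\Gamma^r$, and the factor $\epsilon$ is within $O(\eta)$ of $\epsilon_\sigma$. The functions $\Psi(\epsilon_\sigma\,\cdot)$ are equicontinuous, and only finitely many rational points occur. By (A), it suffices to ensure that $\chi\circ\log h(\kappa^{1/d}Mu)$ has a non-major coefficient for each $\chi$ in a finite set that is independent of $\sigma,\kappa,M$.

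For such a $\chi$, choose a homogeneous part of $\chi\circ\log h$ with a non-major coefficient. Choose a $\Q$-linear map ${}^*\R\to\Q$ that kills the major coefficients of this degree but not that coefficient. Applied to the chosen part, it gives a non-zero rational form $\Theta_\chi$. Applied after the substitution, it gives $\Theta_\chi\circ M$ times a power of $\kappa$. So $\Theta:=\prod_\chi\Theta_\chi$ works.

For (3), take $M$ to be the identity in (2). On the cell, each $\kappa P_i(u)$ is congruent to $\kappa$ modulo $q$ and equals $(\sigma+O(\eta))X$. Hence each $a^{\kappa P_i(u)}\Gamma$ is within $O(\eta)$ of $Z_{\sigma,\kappa}$. Letting $\beta,\eta\to0$ gives the first inclusion.

Next take $x=je$, with $j\equiv1\bmod q$ and $|\kappa^{1/d}j/T-\sigma^{1/d}|\leq\eta$. The corresponding tuples are within $O(\eta)$ of $V_{\sigma,\kappa}$. They are diagonal, with common entry $a^{\kappa j^d}\Gamma$. The polynomial $\log h_0(\kappa j^d)$ is irrational at scale $T$, so by (A) these entries come within $O(\eta)$ of every point of $Z_{\sigma,\kappa}$. Let $\eta\to0$.
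\end{proof}

\subsection{A lower bound that survives refinement}
A \emph{refinement} of $a$ is an element $\wt a=(a,a')$ attached to a product nilmanifold $\wt G/\wt\Gamma=G/\Gamma\times G'/\Gamma'$. We write $\pi$ for the projection to the first factor, and we put tildes on the objects attached to $\wt a$. We may use a common $q$ for $a$ and $\wt a$. By parts (2) and (3) of Lemma~\ref{L:local}, $\pi$ maps $\wt V_{\sigma,\kappa}$ onto $V_{\sigma,\kappa}$, and hence $\wt Z_{\sigma,\kappa}$ onto $Z_{\sigma,\kappa}$.

\begin{lemma}\label{L:positive}
Let $F\colon G/\Gamma\to[0,1]$ be continuous, $a\in{}^*G$ and $\beta>0$. There is $c>0$ such that, for every refinement, every continuous $\wt F\colon\wt G/\wt\Gamma\to[0,1]$ and all $\sigma,\kappa$,
$$
\int\wt F^{\otimes r}\,dm_{\wt V_{\sigma,\kappa}}\geq c\Bigl(\int F^r\,dm_{Z_{\sigma,\kappa}}-\beta-r\int|\wt F-F\circ\pi|\,dm_{\wt Z_{\sigma,\kappa}}\Bigr).
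$$
\end{lemma}

\begin{proof}
We drop the subscripts $\sigma,\kappa$. Let $K$ be the connected group of which $Z$ is an orbit, and let $L:=\epsilon_\sigma H\epsilon_\sigma^{-1}$ be that of $V$. Comparing tangent spaces in Lemma~\ref{L:local}(3) shows that $L\subset K^r$, and that $L$ contains the diagonal subgroup $K^\Delta$. So $L=L_i\rtimes K^\Delta$, where $L_i$ is the kernel of the $i$-th coordinate. Each fibre of the $i$-th coordinate map $V\to Z$ is therefore a single $L_i$-orbit. The same holds with tildes. Since $\pi(\wt L)=L$ and $\pi(\wt K)=K$, we have $\pi(\wt L_i)=L_i$.

Let $U$ be a small neighborhood of the identity in $H$. Let $\nu$ be the law of $\epsilon_\sigma g\epsilon_\sigma^{-1}(\zeta,\dots,\zeta)$, where $g$ is uniform in $U$ and $\zeta$ independently has law $m_Z$. All marginals of $\nu$ equal $m_Z$. If $U$ is small enough, independently of $\sigma$ and $\kappa$, then $\int F^{\otimes r}d\nu\geq\int F^rdm_Z-\beta$. We may also assume that $g\mapsto gv$ is injective on $U$ for every $v$ in the finitely many orbits $H\gamma(\kappa^{1/d}e)\Gamma^r$. Then $\nu=w\,m_V$ with $0\leq w\leq1/c$, for some $c>0$ independent of $\sigma$ and $\kappa$.

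Put $\wt\nu:=(w\circ\pi)\,m_{\wt V}$. The conditional measures of $m_{\wt V}$ given the $i$-th coordinate are $\wt L_i$-invariant. They therefore project to the unique $L_i$-invariant probability measures on the fibres in $V$. The function $w$ has mean $1$ on almost every such fibre. Hence all marginals of $\wt\nu$ equal $m_{\wt Z}$, and
$$
c^{-1}\int\wt F^{\otimes r}dm_{\wt V}\geq\int\wt F^{\otimes r}d\wt\nu\geq\int F^{\otimes r}d\nu-r\int|\wt F-F\circ\pi|\,dm_{\wt Z}.\qedhere
$$
\end{proof}

\subsection{Distribution of a single value}

\begin{lemma}\label{L:L2}
Let $P$ be an integer form of degree $d$ in $n_0+1$ variables, with rank at least $n_0$. Let $u_\infty$ be a real point with $P(u_\infty)\neq0$. Let $\hat u\in\wh\Z^{n_0+1}$ be such that $P(\hat u)$ is a unit. Suppose that $Q$ is sufficiently divisible and that $\CB$ is a sufficiently small cube centered at $u_\infty$. Then the cell $\CC_N=\{u\in N\CB\colon u\equiv\hat u\bmod Q\}$ satisfies
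$$
\E_{u\in\CC_N}\phi(P(u))\leq\bigl(C_1\E_{m\in\Pi}\phi(m)\bigr)^{1/2},\qquad\Pi:=\{m\in N^dP(\CB)\colon m\equiv P(\hat u)\bmod Q\},
$$
for all unbounded $N$ and all internal $\phi$ with $0\leq\phi\leq1$. Here $C_1:=4d(n_0+1)$.
\end{lemma}

\begin{proof}
By Cauchy--Schwarz, it suffices to show that two random points of the cell have the same value with probability at most $(C_1+o(1))/|\Pi|$. Apply Theorem~\ref{T:Birch} to $P(u)-P(u')$.

The local factors at the primes $p\nmid Q$ do not depend on the cell, and their product is at most $2$ for sufficiently divisible $Q$. Let $p\mid Q$, and assume that $4\mid Q$. The class of $\hat u$ is invariant under multiplication by $1+Q\Z_p$. So the law of the unit $P(u)$ is invariant under multiplication by $(1+Q\Z_p)^d=1+dQ\Z_p$, and the local factor is at most the power of $p$ in $dQ$. Thus $\mathfrak S\leq2dQ$.

By Euler's identity, $\nabla P(u_\infty)\neq0$. Integrating first in the direction of the largest partial derivative, we see that for small $\CB$ the law of $P$ on $\CB$ has density at most $2(n_0+1)/|P(\CB)|$. This also bounds $\mathfrak J$, which is the integral of the square of the density.
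\end{proof}

\begin{lemma}\label{L:dilation}
Fix $Q\in\N$. Let $\kappa=\kappa_0p$ be random, where $\kappa_0\leq L$ is composed of primes dividing $Q$, $p\leq L$ is a prime not dividing $Q$, and the probability of $\kappa$ is proportional to $1/\kappa$. For $b$ coprime to $Q$, put
$$
\vartheta_b(m):=\E_\kappa\,\kappa Q\,\one_{m\equiv\kappa b\bmod\kappa Q}.
$$
As $L\to\infty$, we have $\vartheta_b\to1$ in $L^2(\wh\Z)$, and $\kappa$ becomes equidistributed modulo $Q$.
\end{lemma}

\begin{proof}
Let $s_0:=\sum1/\kappa_0$ and $s_1:=\sum1/p$. Then $s_0\to Q/\varphi(Q)$ and $s_1\to\infty$. Write $m=m_0m'$, where $m_0\in\N$ is composed of primes dividing $Q$ and $m'$ is a unit at these primes. Then
$$
\vartheta_b(m)=\frac Q{s_0s_1}\,\one_{m_0\leq L}\,\#\{p\leq L\colon p\mid m',\ pb\equiv m'\bmod Q\}.
$$
Condition on the components of $m$ at the primes dividing $Q$. The count is then a sum of independent indicators, with mean $(1+o(1))s_1/\varphi(Q)$ by Dirichlet's theorem. Its variance is at most its mean, and the first claim follows. The second follows because $\vartheta_1$ is the density of $\kappa(1+Q\zeta)$ for uniform $\zeta\in\wh\Z$.
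\end{proof}

\subsection{End of the proof of Theorem~\ref{T:density}}\

\smallskip\noindent\emph{Decomposition.}
Let $f$ be the indicator of ${}^*E\cap[2X]$, and write $\|\phi\|:=\E_{m\in[2X]}|\phi(m)|$. Nilsequences form an algebra that is closed under composition with continuous functions. The orthogonal projection onto their closure, in $L^2$ of the Loeb measure on $[2X]$, is therefore a conditional expectation.

Let $f_{\rm st}$ be an internal function with values in $[0,1]$ that represents the projection of $f$. Let $f_{\rm un}:=f-f_{\rm st}$, extended by zero outside $[2X]$. It is orthogonal to all nilsequences. By the inverse theorem \cite{GTZ}, in the form of \cite[Theorem~4.3]{FH}, it is uniform for every $N\asymp T$. In particular $\E_{m\in[X]}f_{\rm st}(m)\geq\delta$.

Choose $\beta>0$ with $2\beta<\delta$ and $(\delta-2\beta)^r-\beta-4r\beta\geq\delta^r/2$. Choose a nilsequence $\psi(m)=F(a^m\Gamma)$ with $0\leq F\leq1$ and $\|f_{\rm st}-\psi\|\leq\beta$. Let $c$ be given by Lemma~\ref{L:positive}, and put $c_0:=c\delta^r/2$.

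Next choose $0<\beta'\leq\beta$ with $r(8C_1)^{1/2}\beta'^{1/4}\leq c_0/8$. Choose a nilsequence $\wt\psi(m)=\wt F(\wt a^m\wt\Gamma)$ with $0\leq\wt F\leq1$ and $\|f_{\rm st}-\wt\psi\|\leq\beta'$. We may assume that $\wt a$ refines $a$. Put $I(\sigma,\kappa):=\int\wt F^{\otimes r}dm_{\wt V_{\sigma,\kappa}}$. By Lemma~\ref{L:positive}, Lemma~\ref{L:local}(1) and Jensen's inequality,
\begin{equation}\label{E:mainterm}
\int_0^1\E_{\kappa\bmod q}I(\sigma,\kappa)\,d\sigma\geq c_0.
\end{equation}

\smallskip\noindent\emph{The sublattices.}
Apply Lemma~\ref{L:local}(2) to $\wt a$ and $\wt F^{\otimes r}$ with accuracy $c_0/8$, obtaining $\eta$ and $\Theta$. Decrease $\eta$ so that $1/2<P_i<2$ within distance $\eta$ of $e$. Multiply $\Theta$ by $\prod_{i<j}(P_i-P_j)$ and by a non-zero rational form that vanishes at the rational points of the hypersurface to be avoided.

Put $\Lambda:=\prod_iP_i$. Let $\CA$ consist of the matrices in $\CA_\Theta$ whose first two columns $v,v'$ satisfy
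$$
v\equiv e\bmod q,\qquad v_1>0,\qquad|v/v_1-e|<\eta,\qquad\gcd(\Lambda(v),\Lambda(v'))=1.
$$
This set is rich. It contains the identity because $\Lambda(e)=1$. Given $A\in\CA$, let $e_1,e_2$ be the first two basis vectors of its domain. For the first column $w$ of $A'$, take any vector congruent to $e_1$ modulo $q$ in a narrow open cone around $e_1$. For each prime $p\mid\Lambda(Aw)$, one of $\Lambda(Ae_1)$ and $\Lambda(Ae_2)$ is prime to $p$. Require the second column of $A'$ to be congruent modulo $p$ to the corresponding basis vector. These matrices $A'$ are Zariski dense, and the condition $AA'\in\CA_\Theta$ removes only a proper subvariety.

Apply Theorem~\ref{T:control} with this $\CA$ and $\ve=c_0/(8r)$, obtaining $A$ and $Y$. Let $v$ be the first column of $A$.

\smallskip\noindent\emph{The cell and the dilation.}
Choose $\hat u\in\wh\Z^{n_0+1}$ as follows. Its component at $p$ is $e_1$ if $p\mid q$. At every other prime it is $e_1$ or $e_2$, chosen so that $\Lambda(M_y\hat u)$ is a unit. The vector $M_y\hat u$ does not depend on $y$.

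Choose a multiple $Q$ of $q$ and a cube $\CB$ centered at $e_1$ such that Lemma~\ref{L:L2} applies to all the forms $P_i\circ M_y$. These forms have rank at least $n_0$: the construction in Proposition~\ref{P:induction} makes $P_i\circ A$ a form of rank $n_0$, by Lemma~\ref{L:generic}(1). Take $\CB$ so small that $|M_yu/v_1-e|<\eta$ for all $u\in\CB$ and $y\in Y$.

Let $\kappa$ be as in Lemma~\ref{L:dilation}. Take $L$ so large that $\|\vartheta_b\|_2\leq2$ for all $b$, and that $\kappa\bmod q$ is within $c_0/8$ of uniform in total variation. For $\sigma\in(0,1)$, put
$$
N:=(\sigma X/\kappa)^{1/d}/v_1,\qquad\CC_N:=\{u\in N\CB\colon u\equiv\hat u\bmod Q\},\qquad m_i:=\kappa P_i(M_yu).
$$
For $u\in\CC_N$ we have $m_i\in\sigma XJ\subset(0,2X]$, where $J:=P_i(M_y\CB)/v_1^d\subset[1/2,2]$.

\smallskip\noindent\emph{The count.}
Let $\phi:=|f_{\rm st}-\wt\psi|$. In $\prod_if(m_i)$, replace $f$ by $\wt\psi$ one factor at a time. Theorem~\ref{T:control} bounds each of the $r$ terms that contain $f_{\rm un}(\kappa\,\cdot)$ by $c_0/(8r)$. Lemma~\ref{L:local}(2) evaluates the final term. Thus, for all $\sigma$ and $\kappa$,
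\begin{equation}\label{E:count}
\E_{y\in Y}\E_{u\in\CC_N}\prod_if(m_i)\geq I(\sigma,\kappa)-\frac{c_0}4-\sum_i\E_{y\in Y}\E_{u\in\CC_N}\phi(m_i).
\end{equation}
Fix $i$ and $y$, and let $b:=P_i(M_y\hat u)\bmod Q$. By Lemma~\ref{L:L2},
$$
\bigl(\E_{u\in\CC_N}\phi(m_i)\bigr)^2\leq\frac{C_1}{\sigma X|J|}\sum_{m\in\sigma XJ}\phi(m)\,\kappa Q\,\one_{m\equiv\kappa b\bmod\kappa Q}.
$$
The right side changes infinitesimally when $\sigma$ does, so standard parts commute with integration in $\sigma$. Also $\int_0^1\one_{\sigma J}(s)(\sigma|J|)^{-1}d\sigma\leq2$ for every $s$. Hence the average of the right side over $\sigma$ and $\kappa$ is at most
$$
4C_1\E_{m\in[2X]}\phi(m)\vartheta_b(m)\leq8C_1\|\phi\|^{1/2}\leq8C_1\beta'^{1/2}.
$$
By the choice of $\beta'$, the last term of \eqref{E:count} is at most $c_0/8$ on average. By \eqref{E:mainterm} and the choice of $L$, the average of $I$ is at least $7c_0/8$.

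The left side of \eqref{E:count} is therefore positive for some $\sigma$ and $\kappa$. For some $y$, a positive proportion of the $u\in\CC_N$ then have all $m_i\in{}^*E$. The zeros of $\Theta\circ M_y$ form an infinitesimal proportion of the cell. So there is $x=M_yu$ with $\Theta(x)\neq0$ and $\kappa P_i(x)\in{}^*E$ for all $i$. The theorem follows by transfer.\qed

\end{document}
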